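\documentclass[12pt]{article}
\usepackage[a4paper,textwidth=6.3in,textheight=8.7in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{question}{Question}
\DeclareMathOperator{\sat}{sat}

\title{Tuza's Saturation Conjecture Fails in Every Uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we disprove a conjecture of Tuza on saturation numbers, together with its extension to hypergraphs. For a $k$-uniform hypergraph $F$, let $\sat(n,F)$ be the least number of edges in a maximal $F$-free $k$-uniform hypergraph on $n$ vertices. Tuza conjectured in the 1980s that $\sat(n,F)/n$ converges for every graph $F$. The extension asserts that $\sat(n,F)/n^{k-1}$ converges for every $k$-uniform $F$.

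We give two constructions. The first is a graph $F$ on $468$ vertices such that, for large $n$, we have $\sat(n,F)=\frac{131}{2}n-928$ when $n\equiv16\pmod{100}$ and $\sat(n,F)>(\frac{131}{2}+\frac1{300})n$ otherwise. The second is, for each $k\ge3$, a $k$-uniform hypergraph $F$ on $2^{k+1}-2$ vertices for which $\sat(n,F)/n^{k-1}$ approaches its lower limit only when $n$ is close to a power of two. In this case there is no limit even along an arithmetic progression.
\end{abstract}

\section{Introduction}

Fix a $k$-uniform hypergraph $F$. A $k$-uniform hypergraph $G$ is \textit{$F$-saturated} when it has no copy of $F$, but acquires one as soon as any missing edge is added. The \textit{saturation number} $\sat(n,F)$ is the least number of edges in an $F$-saturated hypergraph on $n$ vertices. It was determined for complete graphs by Erd\H{o}s, Hajnal, and Moon~\cite{EHM} and for complete hypergraphs by Bollob\'as~\cite{Bollobas}. K\'aszonyi and Tuza~\cite{KT} proved that $\sat(n,F)=O(n)$ for every graph $F$, and Pikhurko~\cite{Pikhurko99} proved that $\sat(n,F)=O(n^{k-1})$ in general.

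Tuza~\cite{Tuza} conjectured that $\sat(n,F)/n$ has a limit for every graph $F$; see the survey~\cite{Survey} for the history of the problem. Truszczy\'nski and Tuza~\cite{TT} confirmed this when the lower limit is less than $1$. The corresponding conjecture for hypergraphs, discussed in~\cite{Behague,Pikhurko04}, is that $\sat(n,F)/n^{k-1}$ has a limit for every $k$-uniform $F$.

Convergence is known to fail if several graphs are forbidden at once. Pikhurko~\cite{Pikhurko04} gave an example with four graphs, Chakraborti and Loh~\cite{CL} gave one with three, and Behague~\cite{Behague} found finite families in every uniformity. In Pikhurko's approach one forbids two copies of $K_m$ that overlap or are joined by an edge. A disjoint union of copies of $K_m$ is then saturated and sparse, but it exists only if $m$ divides $n$. To the best of our knowledge, no example consisting of a single graph or hypergraph has been given.

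In this paper, we give such an example for every $k\ge2$. These examples are related to the work of Gy\'arf\'as, Hartke, and Viss~\cite{GHV} on \textit{uniquely} saturated hypergraphs, in which each missing edge creates exactly one forbidden copy. They strip off dominating vertices and recast unique saturation for cliques as a statement about transversals: deleting an edge lowers a transversal number, and only one transversal attains the lower value. They then build examples by extending each $(k-1)$-set with its color in a coloring of a Johnson graph. We use none of their theorems, but both of our constructions have features in common with these ideas.

For graphs, a unique transversal appears inside the forbidden graph. Our graph $F$ cannot be broken into small components by deleting $16$ vertices, but once a certain edge is removed, exactly one set of $16$ vertices does so. We show that every sparse $F$-saturated graph has $16$ dominating vertices playing the role of this set. In their presence, $F$ acts on the remaining vertices like a family of three graphs, and Pikhurko's divisibility obstruction applies. This disproves Tuza's conjecture (Corollary~\ref{cor:graphs}).

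For $k\ge3$, we use a different obstruction. The vertices are labeled by binary vectors, and a $(k-1)$-set is extended by the sums of its subsets. Sums are the colors used for Johnson graphs by Graham and Sloane~\cite{GS}; here the colors are drawn from the vertex set itself. The resulting hypergraphs are uniquely $F$-saturated for a suitable $F$. We prove that every $F$-saturated hypergraph with about as few edges carries an approximate group structure, which forces its order to be near a power of two. This disproves the conjecture for hypergraphs (Corollary~\ref{cor:hypergraphs}).

\section{The Three Gadget Construction}

Fix an integer $m\ge100$. We define three connected graphs $U_0,U_1,U_2$, called \textit{gadgets}. Each $U_i$ has more than $m$ vertices and comes with a set $J_i$ of eight \textit{marked} vertices.
\begin{itemize}
\item $U_0$ consists of two disjoint $m$-cliques $L,R$ and one edge $e=uv$ with $u\in L$ and $v\in R$. The set $J_0$ consists of four vertices of $L$, including $u$, and four vertices of $R$, including $v$.
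\item $U_1$ consists of an $m$-clique and one further vertex adjacent to $34$ vertices of the clique. The set $J_1$ consists of any eight vertices of the $m$-clique.
\item $U_2$ consists of an $m$-clique and an $(m-32)$-clique with exactly one common vertex. The set $J_2$ consists of eight vertices of the $m$-clique, including the common vertex.
\end{itemize}
Let $F_m$ be obtained from the disjoint union of the gadgets by adding all edges between $J_i$ and $J_j$ for $i\ne j$. It has $5m-32$ vertices.

Call a set $T$ of vertices a \textit{transversal} of a graph if it meets every connected subgraph on $m+1$ vertices, or equivalently, if deleting $T$ leaves only components of order at most $m$. For an edge $f$ of $F_m$, let $t(f)$ be the number of common neighbors of its ends, and let $d(f)$ be the larger of their degrees. A vertex is \textit{dominating} if it is adjacent to all other vertices.

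\begin{theorem}\label{thm:gadgets}
The graph $F_m$ has the following three properties.
\begin{enumerate}
\item $F_m$ has no transversal of size at most $16$, and $J_1\cup J_2$ is the only such transversal of $F_m-e$.
\item Let $S$ be a set of $16$ dominating vertices in a graph $G$. If $G-S$ contains a gadget and four $m$-cliques, all five pairwise disjoint, then $G$ contains $F_m$.
\item Both ends of $e$ have degree $m+16$, and their common neighborhood is the clique $J_1\cup J_2$. Every edge $f\ne e$ satisfies $t(f)\ge17$ and $d(f)+t(f)\ge m+33$.
\end{enumerate}
\end{theorem}

\begin{proof}
Note first that each $U_i-J_i$ has at most two components, all of order at most $m$.

For Property 1, let $|T|\le16$. Suppose that two marked vertices from different gadgets lie outside $T$. They are adjacent, and each lies in an $m$-clique of its own gadget. Hence $F_m-e-T$ has a component of order at least $2m-16>m$. So if $T$ is a transversal of $F_m$ or of $F_m-e$, it is the union of two of the sets $J_i$, and the third gadget is untouched. Every gadget is connected and has more than $m$ vertices, while $U_0-e$ has two components of order $m$. This proves Property 1.

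For Property 2, suppose that the gadget in $G-S$ is a copy of $U_i$. Map $U_i$ to this copy and map the $16$ marked vertices of the other two gadgets to $S$. What remains of those two gadgets has at most four components, and we map them into different $m$-cliques. Since the vertices of $S$ are dominating, this embeds $F_m$ in $G$.

For Property 3, the statement about $e$ follows from the definition. There are three kinds of other edges $f$. If $f$ lies in one of the five cliques used to define the gadgets, then $t(f)\ge m-34$ and $d(f)\ge m-33$, and their sum is at least $2m-67\ge m+33$. If $f$ contains the further vertex of $U_1$, then $t(f)=33$ and $d(f)\ge m$. Finally, let $f$ join $J_i$ to $J_j$, where $i<j$. Its ends are both adjacent to the eight marked vertices of the third gadget, to seven more vertices of $J_j$, and to at least three more vertices of $J_i$. Thus $t(f)\ge18$, and $d(f)\ge(m-1)+16$.
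\end{proof}

When $n\equiv16\pmod m$, let $B_n$ be the graph obtained from $(n-16)/m$ disjoint $m$-cliques by adding $16$ dominating vertices.

\begin{corollary}\label{cor:Bn}
If $n\equiv16\pmod m$ and $n\ge6m+16$, then $B_n$ is $F_m$-saturated. It has $\frac{m+31}{2}(n-16)+120$ edges.
\end{corollary}

\begin{proof}
Every subgraph of $B_n$ has a transversal of size at most $16$, so $B_n$ is $F_m$-free by Property 1. A missing edge joins two of the $m$-cliques, so adding it creates $U_0$, and Property 2 applies. The number of edges is $(\frac{m-1}{2}+16)(n-16)+\binom{16}{2}$.
\end{proof}

\section{Sparse $F_m$-saturated Graphs}

We now show that no other $F_m$-saturated graph is nearly as sparse as $B_n$. The quantity $d(f)+t(f)$ is the edge weight of Cameron and Puleo~\cite{CP}, who used it to bound saturation numbers from below. The first part of the following proof is a stability version of their bound.

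\begin{theorem}\label{thm:rigid}
Let $m\ge100$ and let $n$ be sufficiently large. If $G$ is an $F_m$-saturated graph with $n$ vertices and at most $\left(\frac{m+31}{2}+\frac1{3m}\right)n$ edges, then $n\equiv16\pmod m$ and $G\cong B_n$.
\end{theorem}

\begin{proof}
Let $Z$ be the set of vertices of degree at least $n^{1/3}$, so that $|Z|=O(n^{2/3})$. For $x\notin Z$, set $w(x)=\deg(x)+|N(x)\cap Z|$. Each edge contributes at most $2$ to the sum of these weights, so
\begin{equation}\label{eq:weights}
\sum_{x\notin Z}w(x)\le\left(m+31+\frac2{3m}\right)n.
\end{equation}
Call a vertex $x\notin Z$ \textit{cheap} if $w(x)\le m+31$ and \textit{costly} otherwise. Costly vertices have weight at least $m+32$, so by \eqref{eq:weights} there are $\Omega(n)$ cheap vertices.

We first determine the neighborhoods of cheap vertices. Two vertices outside $Z$ are \textit{far} if their distance in $G-Z$ is at least $3$. Each vertex outside $Z$ is far from all but $O(n^{2/3})$ of the others. Let $x,y$ be far and cheap. The graph $G+xy$ contains a copy of $F_m$ in which $xy$ plays the role of some edge $f$. All common neighbors of $x$ and $y$ lie in $Z$, so one of $x,y$ has weight at least $d(f)-1+t(f)$. Property 3 of Theorem~\ref{thm:gadgets} now forces $f=e$.

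It follows that $x$ and $y$ have degree at least $m+15$ and have at least $16$ common neighbors in $Z$. As they are cheap, both have weight exactly $m+31$, they have the same $16$ neighbors in $Z$, and each has exactly $m-1$ neighbors outside $Z$. These $m-1$ neighbors form a clique, being the image of $L-u$ or of $R-v$. Given any two cheap vertices, some third cheap vertex is far from both. Hence this description applies to all cheap vertices, and all of them have the same set $S$ of $16$ neighbors in $Z$.

Next, call a component of $G-S$ a \textit{block} if it is an $m$-clique. We claim that there are $\Omega(n)$ blocks. Since every cheap vertex has weight exactly $m+31$, inequality \eqref{eq:weights} gives
\[
\sum_{y\text{ costly}}\bigl(w(y)-m-31\bigr)\le\left(\frac2{3m}+o(1)\right)n.
\]
A costly vertex $y$ satisfies $1+\deg(y)\le1+w(y)\le(m+33)(w(y)-m-31)$. Therefore the number of vertices that are costly or have a costly neighbor is at most
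\[
\left(\frac{2(m+33)}{3m}+o(1)\right)n\le0.89n.
\]
So at least $n/10$ cheap vertices have no costly neighbor. The $m$-clique formed by such a vertex and its neighbors outside $Z$ consists of cheap vertices. Each of them has only $m-1$ neighbors outside $S$, so this clique is a block. This proves the claim.

Now let $y$ be any vertex outside $S$, possibly in $Z$. Choose a vertex $x$ in a block that does not contain $y$. Then $xy$ is not an edge, and all common neighbors of $x$ and $y$ lie in $S$. Since $t(f)\ge17$ for $f\ne e$, the pair $xy$ plays the role of $e$ in a copy of $F_m$ in $G+xy$, and $S$ is the image of $J_1\cup J_2$. Thus $S$ is a clique, $y$ is adjacent to all of $S$, and $y$ lies in an $m$-clique of $G-S$. As $y$ was arbitrary, the vertices of $S$ are dominating and the $m$-cliques of $G-S$ cover its vertices.

A gadget in $G-S$ would be disjoint from all blocks, since it is connected and has more than $m$ vertices. By Property 2, the graph $G-S$ therefore contains no gadget. Two distinct $m$-cliques with at least $34$ common vertices contain $U_1$. Two with between $1$ and $33$ common vertices contain $U_2$. Two disjoint $m$-cliques joined by an edge contain $U_0$. Hence $G-S$ is a disjoint union of $m$-cliques, which completes the proof.
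\end{proof}

Together with Corollary~\ref{cor:Bn}, this yields the following.

\begin{corollary}\label{cor:graphs}
Let $m\ge100$. For all sufficiently large $n$,
\begin{align*}
\sat(n,F_m)&=\frac{m+31}{2}(n-16)+120&&\text{if $n\equiv16\pmod m$},\\
\sat(n,F_m)&>\left(\frac{m+31}{2}+\frac1{3m}\right)n&&\text{otherwise}.
\end{align*}
In particular, $\sat(n,F_m)/n$ does not converge.
\end{corollary}

The graph described in the abstract is $F_{100}$.

\section{The Doubled Geometry Construction}

From now on, fix $k\ge3$. We write $X+p$ for $X\cup\{p\}$ and $X-x$ for $X\setminus\{x\}$.

For $N\ge k$, take two vertices for each nonzero vector of $\mathbb F_2^N$, and call them the \textit{fiber} of that vector. A set of vertices is \textit{independent} if their vectors are distinct and linearly independent, and \textit{dependent} otherwise. Let $G_N$ be the hypergraph on these $2^{N+1}-2$ vertices whose edges are the dependent $k$-sets. A \textit{flat} is the set of all vertices whose vectors lie in a given subspace of dimension $k-1$. Every flat is a clique on $2^k-2$ vertices, and every edge lies in a flat.

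An independent $k$-set of $G_k$ is a \textit{basis}. The automorphism group of $G_k$ is transitive on bases. Let $F^{(k)}$ be obtained from $G_k$ by adding one basis $e$ as an edge. For example, $F^{(3)}$ comes from the Fano plane by doubling every point, turning every line into a $6$-clique, and adding one more triple. Set
\[
\alpha=\frac{k-1}{2}+\sum_{j=2}^{k-1}\frac{2}{j+1}\binom{k-1}{j}.
\]

\begin{theorem}\label{thm:geometry}
Let $N\ge k$ and $n=2^{N+1}-2$. Then $G_N$ is uniquely $F^{(k)}$-saturated and has $\alpha\binom n{k-1}+O(n^{k-2})$ edges.
\end{theorem}

\begin{proof}
The vectors of a clique of $G_N$ span a space of dimension at most $k-1$. So every clique on $2^k-2$ vertices is a flat, and every embedding $\psi$ of $G_k$ in $G_N$ maps flats onto flats. For $u\in e$, the image of the flat spanned by $e-u$ is then a flat that contains $\psi(e-u)$ but not $\psi(u)$. Hence $\psi(e)$ is independent, and $G_N$ is $F^{(k)}$-free.

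A missing edge $X$ is an independent $k$-set. The vertices in its span induce a copy of $G_k$, so adding $X$ creates $F^{(k)}$. To see that this copy is the only one, let $\psi$ be any embedding of $F^{(k)}$ in $G_N+X$. No nonzero vector lies in the spans of all the sets $X-x$, so $X$ lies in no clique on $k+1$ vertices. Thus $X=\psi(e)$, and again $\psi$ maps flats onto flats. The flats spanned by the sets $e-u$ are mapped into the span of $X$, and they cover all but one fiber of $G_k$. The last fiber lies in a flat spanned by other vertices, so it too is mapped into the span of $X$. The copy is therefore the one already found.

It remains to count edges. Only $O(n^{k-2})$ edges contain no independent $(k-1)$-set. Every other edge has the form $Y+p$, where $Y$ is independent and the vector of $p$ is the sum of the vectors of a unique nonempty $I\subseteq Y$. This edge has exactly $|I|+1$ independent $(k-1)$-subsets. Given $Y$ and $I$, there is one choice of $p$ if $|I|=1$ and there are two otherwise. All but $O(n^{k-2})$ of the $(k-1)$-sets are independent, and the count follows.
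\end{proof}

\begin{corollary}\label{cor:upper}
If $n=2^{N+1}-2+c$, where $N\ge k$ and $0\le c\le2^N$, then
\[
\sat(n,F^{(k)})\le\alpha\binom n{k-1}+O\bigl((c+1)n^{k-2}\bigr).
\]
\end{corollary}

\begin{proof}
Add one clone of each of $c$ vertices of $G_N$. Let a $k$-set be an edge if replacing clones by their originals maps it bijectively onto an edge of $G_N$. The hypergraph $G_N$ is regular of degree $O(n^{k-2})$, so this adds $O(cn^{k-2})$ edges. Any two vertices of $F^{(k)}$ lie in a common edge, so a copy of $F^{(k)}$ cannot use both a vertex and its clone. The new hypergraph is therefore $F^{(k)}$-free.

A missing edge that does not contain a vertex together with its clone lies in an induced copy of $G_N$, so adding it creates $F^{(k)}$. There are $O(cn^{k-2})$ other missing edges, and we reach a saturated hypergraph by adding some of these.
\end{proof}

\section{Sparse $F^{(k)}$-saturated Hypergraphs}

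In this section we recover the addition of vectors from the edges of an arbitrary sparse saturated hypergraph. Asymptotic statements refer to a sequence of hypergraphs whose orders $n$ tend to infinity, and ``almost all'' means all but an $o(1)$ fraction.

Let $G$ be $k$-uniform. For a $(k-1)$-set $Y$, let $N(Y)$ be the set of vertices $p$ such that $Y+p$ is an edge. Call $Y$ \textit{light} if $|N(Y)|\le n^{1/3}$. For light $Y$ and $p\in N(Y)$, define
\[
s(Y,p)=\{y\in Y: Y-y+p\text{ is light}\},\qquad
w(Y)=\sum_{p\in N(Y)}\frac1{1+|s(Y,p)|}.
\]
Set $w(Y)=0$ if $Y$ is not light. An edge with a light $(k-1)$-subset divides one unit of weight equally among all such subsets. Hence
\begin{equation}\label{eq:total}
\sum_Yw(Y)\le|E(G)|,\qquad\text{and}\qquad|N(Y)|\le k\,w(Y)\text{ for light }Y.
\end{equation}
For light $Y$ and nonempty $I\subseteq Y$, let $P(Y,I)$ consist of all $p\in N(Y)$ with $s(Y,p)=I$, together with $y$ itself if $I=\{y\}$.

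Call a $k$-set $X$ \textit{generic} if it is not an edge, all its $(k-1)$-subsets are light, and
\begin{equation}\label{eq:generic}
y\notin s(X-x,p)\quad\text{for all distinct $x,y\in X$ and all $p\in N(X-x)\cap N(X-y)$.}
\end{equation}
A \textit{chart} for $X$ is an embedding $\psi$ of $G_k$ in $G$, not necessarily induced, that maps some basis onto $X$. If $I$ is the image under $\psi$ of a nonempty independent set, we add the vectors of that set and write $\psi[I]$ for the image of the fiber of the sum.

\begin{theorem}\label{thm:local}
Let $G$ be $F^{(k)}$-saturated with $O(n^{k-1})$ edges. Then almost all $k$-sets are generic. If $X$ is generic and $Y$ is a $(k-1)$-subset of $X$, then $w(Y)\ge\alpha$. If moreover $w(Y)=\alpha$, then $X$ has a chart, and every chart $\psi$ for $X$ satisfies
\begin{equation}\label{eq:chart}
P(Y,I)=\psi[I]\qquad\text{for all nonempty $I\subseteq Y$.}
\end{equation}
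\end{theorem}

\begin{proof}
Almost all $k$-sets are not edges, and almost all $(k-1)$-sets are light. Suppose that $X$ meets the first two requirements for being generic but violates \eqref{eq:generic}. Then $X=Y+x$, where $Y$ is light, $p\in N(Y)$, $y\in s(Y,p)$, and $x\in N(Y-y+p)$. Since $Y-y+p$ is light, there are at most $n^{k-1}\cdot n^{1/3}\cdot k\cdot n^{1/3}=o(n^k)$ choices of $(Y,p,y,x)$. This proves the first assertion.

Let $X$ be generic, and consider a copy of $F^{(k)}$ in $G+X$. Suppose first that $X$ plays the role of an edge other than $e$. Then $X$ lies in the image of a flat. Each of the other $\beta=2^k-k-2$ vertices $p$ of this image belongs to $N(X-x)$ for all $x\in X$. By \eqref{eq:generic} we have $s(Y,p)=\emptyset$ for these vertices, so $w(Y)\ge\beta$. On the other hand, $\alpha$ is a sum of $(k-1)+2(2^{k-1}-k)=\beta+1$ terms, each at most $\frac12$. Since $\beta\ge3$, it follows that $w(Y)>\alpha$.

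Otherwise $X$ plays the role of $e$, and so $X$ has a chart. Let $\psi$ be any chart for $X$, let $I\subseteq Y$ be nonempty, and let $p\in\psi[I]\setminus X$. Then $p\in N(X-y)$ for every $y\in X\setminus I$. In particular $p\in N(Y)$, and \eqref{eq:generic} gives $s(Y,p)\subseteq I$. The sets $\psi[I]\setminus X$ are pairwise disjoint, and have one element if $|I|=1$ and two otherwise. Summing over $I$ gives $w(Y)\ge\alpha$. If equality holds, then $N(Y)$ has no further elements and $s(Y,p)=I$ in every case, which is \eqref{eq:chart}.
\end{proof}

The left side of \eqref{eq:chart} does not depend on the chart. This will allow us to merge the additions in different charts into one operation. To exploit it we need the following statement. It is an instance of the known principle that an almost associative operation is close to a group (see~\cite{GL} for background), and we include a proof.

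\begin{theorem}\label{thm:group}
Let $*$ be a commutative operation on a set $W$ of size $M\to\infty$. Suppose that $x*(x*y)=y$ for almost all pairs and $(x*y)*z=x*(y*z)$ for almost all triples. Then $M=(1+o(1))2^j$ for some integer $j=j(M)$.
\end{theorem}

\begin{proof}
For permutations $g,h$ of $W$, let $\rho(g,h)$ be the fraction of points on which they differ. This metric is invariant under inversion and under multiplication on either side. Define $\sigma_x(y)=x*y$ if $x*(x*y)=y$, and $\sigma_x(y)=y$ otherwise. Then $\sigma_x^2$ is the identity, and $\sigma_x(y)=x*y$ for almost all pairs. Since these maps are bijections, almost all triples satisfy
\[
\sigma_x\sigma_y(z)=x*(y*z)=(x*y)*z=\sigma_{\sigma_x(y)}(z).
\]
Call a pair $x,y$ \textit{sound} if $\sigma_x(y)=\sigma_y(x)$ and both $\sigma_x\sigma_y$ and $\sigma_y\sigma_x$ are within distance $\delta$ of $\sigma_{\sigma_x(y)}$. If $\delta$ tends to $0$ slowly enough, at most $\delta^2M^2$ ordered pairs are not sound. Let $W'$ be the set of those $x$ that form a sound pair with all but at most $\delta M$ elements. Then $|W'|\ge(1-\delta)M$. If $x\ne x'$ and $y$ forms a sound pair with both, then $\sigma_x(y)=\sigma_y(x)\ne\sigma_y(x')=\sigma_{x'}(y)$. Hence
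\begin{equation}\label{eq:far}
\rho(\sigma_x,\sigma_{x'})\ge1-2\delta\qquad\text{for distinct $x,x'\in W'$.}
\end{equation}

Let $\Gamma=\{\sigma_a\sigma_b:a,b\in W'\}$. This set contains the identity and is closed under inversion. Fix a representation $g=\sigma_a\sigma_b$ of each $g\in\Gamma$. Say that $y$ \textit{suits} $g$ if $y,g(y)\in W'$ and the pairs $(a,y)$, $(b,y)$, and $(a,\sigma_b(y))$ are sound. All but at most $5\delta M$ elements $y$ suit $g$, and for them
\begin{equation}\label{eq:suits}
\rho(g\sigma_y,\sigma_{g(y)})\le2\delta,\qquad\rho(g\sigma_y,\sigma_yg)\le4\delta.
\end{equation}
Let $g,h\in\Gamma$ and let $y$ suit both. By \eqref{eq:far} and \eqref{eq:suits}, we have $\rho(g,h)\le4\delta$ if $g(y)=h(y)$, and $\rho(g,h)\ge1-6\delta$ otherwise. So the relation $\rho(g,h)<\frac12$ is an equivalence on $\Gamma$, and its classes have diameter at most $4\delta$.

If $y$ suits $g$ and $h^{-1}$, then $gh=(g\sigma_y)(h^{-1}\sigma_y)^{-1}$ is within $4\delta$ of $\sigma_{g(y)}\sigma_{h^{-1}(y)}\in\Gamma$. Define the product of the classes of $g$ and $h$ to be the class of this element. All errors are $O(\delta)$, while distinct classes are at distance at least $1-6\delta$. The product is therefore well defined and associative, and the classes form a group. By \eqref{eq:suits}, the permutation $(g\sigma_y)^2$ is within $4\delta$ of both the identity and $g^2$. Thus every element of the group squares to the identity, and the order of the group is a power of two, say $2^j$.

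For fixed $b\in W'$, the permutations $\sigma_a\sigma_b$ with $a\in W'$ are pairwise inequivalent by \eqref{eq:far}. So $2^j\ge(1-\delta)M$. Conversely, choose one $g$ from each class. The pairs $(y,g(y))$ in which $y$ suits $g$ are all distinct, so $2^j(1-5\delta)M\le M^2$.
\end{proof}

\begin{theorem}\label{thm:power}
Let $G$ be $F^{(k)}$-saturated with $n$ vertices. Then $|E(G)|\ge(\alpha-o(1))\binom n{k-1}$. If $|E(G)|\le(\alpha+o(1))\binom n{k-1}$, then $n=(1+o(1))2^j$ for some integer $j=j(n)$.
\end{theorem}

\begin{proof}
We may assume that $|E(G)|=O(n^{k-1})$. By Theorem~\ref{thm:local}, almost every $(k-1)$-set lies in a generic set and so has weight at least $\alpha$. The first assertion follows from \eqref{eq:total}. Under the hypothesis of the second, we obtain
\begin{equation}\label{eq:L1}
\sum_Y|w(Y)-\alpha|=o(n^{k-1}).
\end{equation}
Call a $k$-set \textit{tight} if it is generic and all its $(k-1)$-subsets have weight exactly $\alpha$. Since $\alpha$ and all weights are multiples of $1/k!$, almost all $k$-sets are tight. Call a $k$-set \textit{perfect} if it has a chart under which the image of every basis is tight.

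We first show that almost all $k$-sets are perfect. Say that $X'$ is an \textit{exchange} of a $k$-set $X$ if $X'=X-y+p$, where for some $x\in X$ the set $X-x$ is light, $p\in N(X-x)\setminus X$, and $y\in s(X-x,p)$. In this situation $X'-x$ is light and $y\in N(X'-x)$. The set $X$ is determined by $X'$, two elements $x,p$ of $X'$, and $y$. So by \eqref{eq:total}, a given $X'$ is an exchange of at most $k^2\sum_{x\in X'}w(X'-x)$ sets. If $\mathcal B$ is any family of $o(n^k)$ sets of size $k$, then by \eqref{eq:L1} the number of sets with an exchange in $\mathcal B$ is at most
\[
k^3\alpha|\mathcal B|+k^2n\sum_Y|w(Y)-\alpha|=o(n^k).
\]
By induction, for each fixed $r$, almost all $X$ have the property that every set reached from $X$ by at most $r$ exchanges, including $X$, is tight.

Let $r$ be the number of bases of $G_k$, let $X$ have this property, and let $\psi$ be a chart for $X$. Consider two moves on bases: replace a vertex by the other vertex of its fiber, or replace it by a vertex whose vector is the sum of its own and that of another member of the basis. By Gaussian elimination, these moves connect all bases. If $B'$ is obtained from $B$ by one move and $\psi(B)$ is tight, then $\psi(B')$ is an exchange of $\psi(B)$. This follows from \eqref{eq:chart} with $|I|\le2\le k-1$. By induction along a shortest sequence of moves from $\psi^{-1}(X)$, every basis has a tight image. Thus $X$ is perfect.

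Next we define the operation. By averaging, there are a $(k-3)$-set $A$ and a vertex $z_0$ such that $A+x+y+z$ is perfect for almost all triples $(x,y,z)$, and $A+x+y+z_0$ is perfect for almost all pairs $(x,y)$. Fix a linear order on the vertices. Whenever the right sides are defined, set
\[
x*y=\min P(A+x+y,\{x,y\}),\qquad\pi(x)=P(A+x+z_0,\{x\}).
\]
The operation $*$ is commutative. Suppose that $A+x+y+z$ is perfect, as witnessed by a chart $\psi$. Let $I,I'$ be distinct nonempty subsets of $\{x,y,z\}$, and let $p\in\psi[I]$ and $q\in\psi[I']$. The set $A+p+q$ is the image of an independent set, so it lies in a tight set for which $\psi$ is a chart. Hence \eqref{eq:chart} gives
\begin{equation}\label{eq:addition}
p*q=\min\psi[I\mathbin{\triangle}I'],\qquad P(A+p+q,\{p\})=\psi[I].
\end{equation}
In particular, $(x*y)*z$ and $x*(y*z)$ are both equal to $\min\psi[\{x,y,z\}]$.

Call a $2$-set $\{p,p'\}$ a \textit{twin pair} if $\pi(p)=\pi(p')=\{p,p'\}$. Distinct twin pairs are disjoint. Let $W$ be the set of their smaller elements. Whenever $A+x+y+z_0$ is perfect, the second equation in \eqref{eq:addition} with $q=z_0$ shows that $\psi[\{x\}]$, $\psi[\{y\}]$, and $\psi[\{x,y\}]$ are twin pairs. It follows that almost all vertices lie in twin pairs, so $|W|=(\frac12+o(1))n$. It also follows that almost all pairs $x,y\in W$ satisfy
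\[
x*y\in W\qquad\text{and}\qquad x*(x*y)=\min\psi[\{y\}]=y.
\]

Finally, on the $o(n^2)$ pairs of $W$ whose product is undefined or lies outside $W$, redefine the product to be a fixed element of $W$. This gives a commutative operation on $W$, and the last display still holds for almost all pairs. For fixed $x$, the map $y\mapsto x*y$ is injective on the elements $y$ satisfying that display. Hence only $o(n^3)$ triples involve a redefined product in $(x*y)*z$ or in $x*(y*z)$, and associativity still holds for almost all triples. By Theorem~\ref{thm:group}, the size of $W$ is asymptotic to a power of two, and therefore so is $n$.
\end{proof}

\begin{corollary}\label{cor:hypergraphs}
Let $k\ge3$. Then $\sat(n,F^{(k)})/n^{k-1}$ does not converge, even if $n$ is restricted to an arbitrary infinite arithmetic progression.
\end{corollary}

\begin{proof}
The progression contains terms $n=2^j+c$ with $c\ge0$ bounded and $j\to\infty$. Along these terms, $\sat(n,F^{(k)})/\binom n{k-1}$ tends to $\alpha$ by Corollary~\ref{cor:upper} and Theorem~\ref{thm:power}. The progression also contains terms $n=3\cdot2^j+O(1)$. Along these, the lower limit of the same ratio is greater than $\alpha$ by Theorem~\ref{thm:power}.
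\end{proof}

\section{Conclusions and Future Directions}

We have shown that in every uniformity a single forbidden hypergraph can make the normalized saturation number oscillate. The two constructions oscillate in different ways. For $k\ge3$ the cause is the scarcity of orders of binary vector spaces, and no congruence condition on $n$ restores convergence. For graphs the cause is divisibility, which leaves room for a weaker form of Tuza's conjecture.

\begin{question}
For every graph $F$, is there an integer $q$ such that $\sat(n,F)/n$ converges along each residue class modulo $q$?
\end{question}

The gap that we prove between the upper and lower limits is small, and we have not determined the upper limit for either construction. We have also made no effort to minimize the order of $F_m$.

\begin{question}
How large can the ratio between the upper and lower limits of $\sat(n,F)/n$ be, and what is the smallest graph $F$ for which they differ?
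\end{question}

\end{document}
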